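# Complete Scars of Exact Eigenstates for Two Smooth Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exact stationary states are proved to concentrate with full weight on unstable periodic orbits that lie in a homoclinic tangle. No smoothing over energy is used. The result holds on an unbounded open set of energies for the Pullen–Edmonds oscillator, and for the Nelson oscillator whenever its stiffness parameter avoids a set of Hausdorff dimension zero.

PACS numbers: 03.65.Sq, 05.45.Mt

Eigenfunctions of chaotic systems can be enhanced along unstable periodic orbits [1,2]. Bogomolny's formula [3] describes these scars after an average over many levels, and Provost and Baranger [4] tested it numerically for a smooth potential. In that formula an orbit contributes a term smaller than the background by a factor of order $\hbar^{1/2}$. The limit of zero smoothing width was left aside in Ref. [4]. One would like to know whether a *single* eigenstate can keep a finite share of its probability on an unstable orbit as $\hbar\to0$.

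For a general hyperbolic orbit the best rigorous results concern approximate eigenstates, or quasimodes, of energy width $\hbar/|\log\hbar|$ [5]. Exact eigenstates are known to concentrate on hyperbolic orbits of integrable systems [6], and to do so with weight $1/2$ for cat maps [7]. Other results on exact states concern neutral bouncing-ball orbits [8,9] or stable motion [10,11]; see Ref. [12] for a review. We know of no earlier proof that exact eigenstates of an explicit smooth potential concentrate on an orbit with transverse homoclinic points. We give one here.

We take $H=\frac12(p_x^2+p_y^2)+V$, with either

$$V=\tfrac12\mu x^2+(y-\tfrac12x^2)^2,\qquad \mu>0,\tag{1}$$

or

$$V=\tfrac12(x^2+y^2+x^2y^2).\tag{2}$$

The first is the Nelson potential [13], used in Ref. [4] with $\mu=0.1$. The second is that of Pullen and Edmonds [14]; any other positive coupling reduces to it by scaling. Let $\gamma_E$ be the libration along $x=0$ at energy $E$, which is orbit no. 1 of Ref. [4]. For potential (2), let $\gamma'_E$ be its mirror image under $x\leftrightarrow y$.

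Write $\nu_\Gamma$ for the normalized time average on a periodic orbit $\Gamma$. We say that normalized states *converge to* a measure if their Wigner distributions tend weakly to it as $\hbar\to0$.

**Theorem.** *For each of these potentials there is an unbounded open set $\mathcal U$ of energies at which $\gamma_E$ is hyperbolic and has transverse homoclinic orbits, and for which the following hold.*

*(a) Take potential (2), any $E\in\mathcal U$ and any $N$. For $\hbar$ outside a set whose part in $(0,h)$ has measure $O(h^N)$, there are exact eigenfunctions, with energies tending to $E$, that converge to $\frac12(\nu_{\gamma_E}+\nu_{\gamma'_E})$.*

*(b) Take potential (1), with $\mu$ outside a set of Hausdorff dimension zero, and any $E\in\mathcal U$. For $\hbar=1,\frac12,\frac13,\dots$ there are exact eigenfunctions, with energies tending to $E$, that converge to $\nu_{\gamma_E}$.*

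*(c) For both potentials, every $\mu>0$ and every $E\in\mathcal U$, there are states $v_\hbar$ converging to $\nu_{\gamma_E}$ and numbers $e_\hbar\to E$ with $\|(\hat H-e_\hbar)v_\hbar\|=O(\hbar^\infty)$.*

The mechanism is that stable orbits imitate the unstable one. Call a periodic orbit *elliptic* if its transverse multipliers lie on the unit circle and are not roots of unity.

**Proposition.** *For each potential there is an unbounded open set $\mathcal U$ such that, for $E\in\mathcal U$, the orbit $\gamma_E$ is hyperbolic, has transverse homoclinic orbits, and satisfies $\nu_{\gamma_E}=\lim_i\nu_{\Gamma_i}$ for some elliptic orbits $\Gamma_i$ with energies tending to $E$.*

We treat the quantal step first. A quasimode need not be close to any eigenfunction, because nearly degenerate levels can mix. We control this mixing by varying a parameter, an idea due to Hassell [8] and applied to stable motion in Refs. [10,11]. For potential (2) the parameter is $\hbar$ itself.

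**Lemma 1.** *Let $H_t=H_0+tW$, with $H_0,W\ge0$, have discrete spectrum for $t>0$. Suppose it has at most $\mathcal N$ eigenvalues below $\bar E$ for $t$ in a compact interval $\mathcal T\subset(0,\infty)$. Fix $\epsilon,w>0$ with $r=4\epsilon/w\le\frac12\min\mathcal T$. Call $t\in\mathcal T$ bad if the spectral subspace of some interval of length $\epsilon$ below $\bar E$ contains unit vectors $u,v$ with $\langle W\rangle_u-\langle W\rangle_v>w$. Then the bad values are covered by $C\mathcal N^2/w$ intervals of length $4r$, where $C$ depends only on $\mathcal T$ and $\bar E$.*

*Proof.* The sum $\Sigma_n(t)$ of the $n$ lowest eigenvalues is the minimum of the trace of $H_t$ over $n$-dimensional subspaces. It is therefore nonnegative, nondecreasing and concave.

Let $t$ be bad, with $n-1$ eigenvalues below the interval in question. Adjoin $v$ or $u$ to their eigenfunctions. Both resulting subspaces give $H_t$ a trace at most $\Sigma_n(t)+\epsilon$. Using the first at $t+r$ and the second at $t-r$, we get

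$$\Sigma_n(t+r)+\Sigma_n(t-r)-2\Sigma_n(t)\le2\epsilon-rw=-rw/2 .$$

So the slope of $\Sigma_n$ drops by at least $w/2$ across $[t-r,t+r]$. By concavity that slope lies between $0$ and $\Sigma_n(t-r)/(t-r)\le Cn$. For given $n$ there are thus at most $2Cn/w$ disjoint intervals of this kind. Double the intervals of a maximal disjoint family and sum over $n\le\mathcal N$. ∎

*Proof of the theorem, given the proposition.* An elliptic orbit $\Gamma$ carries Gaussian-beam quasimodes [15,16]. For all small $\hbar$ there are normalized states $v_\hbar$, supported in a fixed compact set and converging to $\nu_\Gamma$, with $\|(\hat H-e_\hbar)v_\hbar\|=O(\hbar^\infty)$ and $e_\hbar\to H(\Gamma)$. Taking $\Gamma=\Gamma_i$ and letting $i\to\infty$ slowly enough as $\hbar\to0$ proves (c).

For potential (1), apply Lemma 1 with $t=\mu$, $W=x^2/2$ and $h=\hbar$. For potential (2), let $h$ be a power of $1/2$ and write $\hbar=th$ with $1\le t\le2$. Dilating the coordinates by $\sqrt t$ turns $\hat H$ into $t(H_0+tW)$, where $W=x^2y^2/2$ and $H_0$ is the harmonic oscillator with Planck constant $h$. The dilation changes $\langle W\rangle$ only by the factor $t^2$.

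In both cases take $\bar E>E$, $w=h$ and $\epsilon=h^{N+6}$. Since $\mathcal N=O(h^{-2})$, the bad values of $t$ are covered by $O(h^{-5})$ intervals of length $16h^{N+5}$. For potential (2), summing over $h$ gives the exceptional set in (a).

For potential (1), the values of $\mu$ that are bad for infinitely many $\hbar=1/k$ form a set of dimension at most $6/(N+5)$. Intersect these sets over $N$, and then take the union over countably many $\mathcal T$ and $\bar E$. This gives the exceptional set in (b). In neither case does the exceptional set depend on $\Gamma_i$.

Suppose now that $t$ is not bad. Project the quasimode of $\Gamma_i$ on the spectral interval of $H_t$ of length $\epsilon$ centered at its quasi-energy. This changes it by $O(\hbar^\infty)$ in the graph norm of $\hat H$. Because $W\le C\hat H$, the mean of $W$ in the projected state tends to $\int W\,d\nu_{\Gamma_i}$. The interval therefore contains an eigenvalue, and its eigenfunction $\psi$ satisfies

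$$\langle W\rangle_\psi\le\int W\,d\nu_{\Gamma_i}+o(1).$$

The integral tends to zero with $1/i$, since $W$ vanishes on $\gamma_E$. Letting $i\to\infty$ slowly, we obtain eigenfunctions with energies tending to $E$ and with $\langle W\rangle\to0$.

Every limit of their Wigner distributions is a flow-invariant probability measure on the shell $H=E$ [17], and it is carried by $\{W=0\}$. For potential (1) the only trajectory with $W\equiv0$ is $\gamma_E$, which proves (b).

For potential (2), analyticity in time leaves only $\gamma_E$ and $\gamma'_E$. Replace $\psi$ by the larger of its even and odd parts under $x\leftrightarrow y$, normalized. This is still an eigenfunction, and $\langle W\rangle$ has at most doubled. The two orbits now have equal weights, which proves (a). ∎

It remains to prove the proposition. The first step is to find the high-energy limit of the motion near $\gamma_E$.

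**Lemma 2.** *For each potential there is a sequence of energies tending to infinity with the following property. After a linear change of coordinates on a section transverse to $\gamma_E$, and an affine change of the parameter $\sqrt E$ near each of these energies, the return maps converge uniformly on bounded sets of complex points and parameters. For potential (1) the limit is*

$$\bar Y=Y+\kappa X-X^3,\qquad \bar X=X+\bar Y.\tag{3}$$

*For potential (2), over half a period of $\gamma_E$, it is*

$$\bar Z=S\big(e^{i(\omega-|Z|^2)}Z\big).\tag{4}$$

*Here bars denote images, $Z=U+iV$ represents the point $(U,V)$, and $S(U,V)=(\sigma U,V/\sigma)$ with $\sigma=1+\sqrt2$.*

*Proof for potential (1).* Put $p=p_x$, $z=(x,p)$, $E=A^2$, $y=\rho\cos\theta$ and $p_y=-\sqrt2\rho\sin\theta$. Use $s=\theta/\sqrt2$ as the time on the energy shell. Then $z$ obeys the Hamiltonian $K=A^2-\rho^2$, of period $T=\sqrt2\pi$, where

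$$\rho=\tfrac12x^2\cos\theta+\big(A^2-\tfrac12p^2-\tfrac12\mu x^2-\tfrac14x^4\sin^2\theta\big)^{1/2}.$$

Thus $K=K_2+K_4+O(A|z|^6)$ for small complex $z$, with

$$K_2=\tfrac12(p^2+Qx^2),\qquad Q=\mu-2A\cos\theta,\qquad K_4=\tfrac14x^4+\frac{K_2x^2\cos\theta}{2A}.$$

The Prüfer angle accumulated by $\phi''+Q\phi=0$ on $[0,T/2]$ is continuous in $A$ and tends to infinity. So there are $A_n\to\infty$ for which a solution satisfies $\phi'(0)=\phi'(T/2)=0$. This solution is even and $T$-periodic. Normalize it by $\max|\phi|=1$ and $m=\phi(0)>0$. We take $A=A_n$ until further notice. In this part of the proof, $\lesssim$, $\approx$ and $\tilde O$ ignore fixed powers of $A_n$.

Let $s_0$ be the zero of $Q$ in $(0,T/2)$. On $[0,s_0]$ we have $\phi>0$ and $0\le\phi'/\phi\le\sqrt{2A}$. Comparison with a hyperbolic cosine shows that $\phi=O(e^{-c\sqrt A})$ on each compact subset of $\{\cos\theta>0\}$. In particular $m$ is exponentially small.

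On $[s_0,T/2]$ the function $Q$ increases. For any solution $f$, the logarithmic derivative of $f'^2+(1+Q)f^2$ is bounded there by $1+Q'/(1+Q)$, so this quantity varies by at most a factor $CA$. Hence $\phi(s_0)\approx|\phi(T/2)|\approx1$ and $|\phi'|\lesssim1$.

Let $\chi$ be the solution that is odd about $T/2$ and has $\phi\chi'-\phi'\chi=1$. On $[s_0,T/2]$ we have $|\chi|+|\chi'|\lesssim1$, while on $[0,s_0]$

$$\frac{\chi(s)}{\phi(s)}=\frac{\chi(s_0)}{\phi(s_0)}-\int_s^{s_0}\phi^{-2}.$$

Write $z_f=(f,f')$. It follows that $|z_\chi|\lesssim1/m$ on $[0,T]$, and that

$$z_\chi(T)=z_\chi(0)+Lz_\phi(0),\qquad L=-2\chi(0)/m>0,\qquad L\approx m^{-2}.\tag{5}$$

We need two integrals over a period,

$$\alpha=-2\int\phi^2\cos\theta\,ds,\qquad\beta=\int K_4(z_\phi)\,ds.$$

Integration by parts gives $\alpha=A^{-1}\int(\phi'^2-\mu\phi^2)$. The zeros of $\phi$ become dense in $\{\cos\theta<0\}$, and $\phi$ is exponentially small inside $\{\cos\theta>0\}$. Since $\max|\phi|=1$, this forces $\int\phi'^2\to\infty$. Therefore $\alpha>0$ and $\alpha\approx1$.

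For $\beta$, integrate $(\phi^4)''=12\phi^2\phi'^2-4Q\phi^4$ against $\cos\theta$ to eliminate $\phi'$. The result is

$$\beta=\int\phi^4\Big[\frac14-\frac23\cos^2\theta+\frac{8\mu-1}{24A}\cos\theta\Big]ds.$$

On compact subsets of $\{\cos\theta<0\}$ the Liouville–Green approximation [18] gives $\phi=c_nQ^{-1/4}[\cos\int_{T/2}^s\sqrt Q+o(1)]$, with $|c_n|\approx1$. Fix a small $d>0$ and let $n$ be large. Then

$$\int\phi^4\ge C^{-1}\frac{c_n^4}{A}\log\frac1d,\qquad\int\phi^4\cos^2\theta\le C\frac{c_n^4}{A}+d^2\int\phi^4,$$

with $C$ independent of $d$. Hence $\beta=(\frac14+o(1))\int\phi^4$, so $\beta>0$ and $\beta\approx1$.

Now let $A$ vary. Write $z=az_\phi+bz_\chi$ on $[0,T]$, and set

$$a(0)=RX,\qquad b(0)=RY/L,\qquad R=(4L\beta)^{-1/2},\qquad A-A_n=-\kappa/(L\alpha),$$

with $X,Y,\kappa$ bounded and complex. With $\tilde K=K-K_2|_{A_n}$, the equations of motion are $a'=z_\chi\cdot\nabla\tilde K$ and $b'=-z_\phi\cdot\nabla\tilde K$.

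As long as $|z|\lesssim m$, the gradient of $\tilde K$ is $\tilde O(m^3)$ and its Hessian is $\tilde O(m^2)$. Thus $a'=\tilde O(m^2)$ and $b'=\tilde O(m^3)$. By continuity, $z=a(0)z_\phi+\tilde O(m^2)$ on the whole period. Inserting this in the equation for $b$ gives

$$b(T)=b(0)-(A-A_n)\alpha\,a(0)-4\beta\,a(0)^3+\tilde O(m^4).$$

By Eq. (5), the next period starts from $\big(a(T)+Lb(T),\,b(T)\big)$. In the variables $X,Y$ this is Eq. (3), with an error $\tilde O(m)\to0$.

*Proof for potential (2).* Put $E=A^2/2$, $y=\rho\sin s$ and $p_y=\rho\cos s$. With $s$ as the time, the reduced Hamiltonian $E-\rho^2/2$ is exactly

$$K=\frac{K_2}{1+x^2\sin^2s},\qquad K_2=\tfrac12p^2+\tfrac12(1+A^2\sin^2s)x^2 .$$

Set $A=A_n+\omega/2$ with $A_n=\pi n$, and consider first the linear equation at $A_n$ on $[0,\pi/2]$. The substitution $\zeta=2\sqrt{A_n}\sin(s/2)$, $x=(d\zeta/ds)^{-1/2}f$ turns it into

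$$f_{\zeta\zeta}+[\zeta^2+O(1/A_n)]f=0.$$

Without the error term, the even and odd solutions are $\sqrt\zeta\,J_{\mp1/4}(\zeta^2/2)$, which are $O((1+\zeta)^{-1/2})$. By variation of constants the error term changes their coefficients by only $O(A_n^{-1}\log A_n)$.

We thus obtain an even solution $u_1$ and an odd solution $u_2$ with $|u_k|\le C\Omega^{-1/2}$ and $|u_k'|\le C\Omega^{1/2}$, where $\Omega=A_n\sin s+\sqrt{A_n}$. Away from $s=0$, the solution $x=c_1u_1+c_2u_2$ satisfies

$$\Omega^{1/2}x-i\Omega^{-1/2}p=Ze^{i[A_n(1-\cos s)-\pi/4]}+o(1),\qquad Z=c_1e^{i\pi/8}+c_2e^{-i\pi/8}.\tag{6}$$

In the full system, $c_1$ and $c_2$ evolve under

$$K-K_2|_{A_n}=\big(\tfrac12\omega A_n-K_2|_{A_n}\big)x^2\sin^2s+o(1).$$

This Hamiltonian is uniformly bounded for bounded complex $c_1,c_2,\omega$. By Eq. (6) it converges weakly in $s$ to $\frac12\omega j\sin s-j^2\sin^2s$, where $j=|Z|^2/2$ is the transverse action. Cauchy's estimates and the Arzelà–Ascoli theorem then give convergence of the flows. The limiting flow from $0$ to $\pi/2$ multiplies $Z$ by $e^{i\vartheta}$, with $\vartheta=\omega/2-\pi|Z|^2/4$.

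The second quarter period is the time reverse of the first. By Eq. (6), reversing $p$ at $s=\pi/2$ and flowing back to $s=0$ yields $e^{2i\vartheta}Z$ with its two components exchanged. Reversing $p$ at $s=0$ changes the sign of $c_2$. This is the map $R_0(U,V)=(\sigma V,U/\sigma)$, since $\cot(\pi/8)=\sigma$. The composition is $S(e^{2i\vartheta}Z)$, which becomes Eq. (4) after rescaling $Z$. ∎

Both limit families can be written as

$$F_\delta(X,Y)=(X,Y)+\delta\,(Y,\;X-2X^3)+O(\delta^2).\tag{7}$$

For Eq. (3), put $\kappa=\delta^2$ and use $(X-Y/2)/(\sqrt2\delta)$ and $Y/(\sqrt2\delta^2)$ as the new coordinates. The map is then a half drift, a kick and a half drift.

For Eq. (4), put $\omega=-\pi/4+\delta^2/2$. The linear part has trace $2\sqrt2\cos\omega$, and at $\delta=0$ it is a shear. Its fixed line is an eigenline of $R_0$, which reverses the map. Take area-preserving coordinates along the eigenlines of $R_0$, with $X$ the Euclidean length along the fixed line. The derivative of the trace shows that the shear is $(X+2Y,Y)$. Replacing $(X,Y)$ by $(\delta X,\delta^2Y/2)$ gives Eq. (7).

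In both cases $F_\delta$ is entire in $(X,Y,\delta)$ and is an area-preserving automorphism of $\mathbb C^2$. It is odd, and the reflection in either axis conjugates it to its inverse. For small $\delta>0$ the origin is a saddle, with invariant curves $\mathcal W^u$ and $\mathcal W^s$ exchanged by each reflection.

Call a tangency between these curves *generic* if it is quadratic and the two arcs cross at nonzero speed as the parameter varies. Dujardin [19] derived generic tangencies from degenerate ones for dissipative complex maps. The real, conservative case needed here is handled differently.

**Lemma 3.** *Each of the families (7) has a generic homoclinic tangency at some $\delta>0$.*

*Proof.* We first find a tangency of finite order. As $\delta\to0$, bounded arcs of the right-hand branch of $\mathcal W^u$ converge in $C^1$ to the separatrix $X=\operatorname{sech}s$ of the vector field in Eq. (7), one iterate corresponding to a time $\delta+O(\delta^2)$ [20]. So for $\delta\le\delta_0$, with $\delta_0$ small, this branch runs through the open first quadrant and crosses the $X$ axis transversally at a point $z_\delta$ near $(1,0)$.

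The branch then enters the closed quadrant $\mathcal Q=\{X\ge0\ge Y\}$, and a fundamental arc of it lies in $\mathcal Q\cap\{X-Y\le\frac14\}$. In this triangle each iterate reduces $X-Y$ by at least the factor $1-\delta/2$. If the branch never left $\mathcal Q$, it would therefore lie in $\mathcal W^s$. Ushiki's theorem [21] excludes this: a real map that extends to an automorphism of $\mathbb C^2$ has no saddle connection.

Let $\mathcal C_k(\delta)$ be the arc of $\mathcal W^u$ from $z_\delta$ to $F_\delta^k(z_\delta)$. Choose $k$ so that $\mathcal C_k(\delta_0)\not\subset\mathcal Q$. For this $k$ and sufficiently small $\delta$, the arc is short and lies in $\mathcal Q$. Hence

$$\delta_*=\inf\{\delta:\mathcal C_k(\delta)\not\subset\mathcal Q\}>0 .$$

At $\delta_*$ the arc lies in $\mathcal Q$ and touches an axis at a point where it crosses that axis for some $\delta_j\downarrow\delta_*$. This point is not an end of the arc. Indeed the crossing at $z_\delta$ is transverse, and $F_\delta^k(z_\delta)$, being the mirror image of $F_\delta^{-k}(z_\delta)$, is interior to $\mathcal Q$. The contact has finite order by analyticity. Reflecting in the axis, we find that $\mathcal W^s$ touches $\mathcal W^u$ from one side at $\delta_*$ and crosses it at each $\delta_j$.

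We now improve this tangency. Near the origin use Moser's normal form [22], which depends analytically on $\delta$:

$$(\xi,\eta)\mapsto(\xi e^{\ell},\eta e^{-\ell}),\qquad\ell=\ell(I,\delta),\qquad I=\xi\eta .$$

Since $F_\delta$ has no quadratic terms, $\ell'=\partial_I\ell$ at $I=0$ can be read from the resonant cubic term of Eq. (7). This gives $|\ell'|=\frac32\delta+O(\delta^2)\ne0$.

The area-preserving maps that commute with the normal form are $\pm(\xi e^{c(I)},\eta e^{-c(I)})$. Each reflection is such a map followed by $\xi\leftrightarrow\eta$. Conjugating by the map with exponent $c/2$, we may assume that the reflections are $(\xi,\eta)\mapsto\pm(\eta,\xi)$.

Iterate the tangency backward to a point $(\xi_*,0)$ with $\xi_*>0$. There the stable arc is an analytic graph $\eta=g(\xi,\delta)$ over a short closed interval $\mathcal J$ around $\xi_*$. Changing the sign of $\eta$ if necessary, we have $g(\xi,\delta_*)<0$ for $\xi\ne\xi_*$, while $g(\cdot,\delta_j)$ takes positive values. Along the arc put $I=\xi g$. Where $I>0$, define

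$$\tau(\xi,\delta)=\frac{\log(\xi^2/I)}{2\ell(I,\delta)},\qquad\tau_0(\delta)=\min_\xi\tau(\xi,\delta).$$

Thus $\tau$ is the number of iterates, not necessarily an integer, from the symmetry line $\xi=\eta$. The minimum is interior, and $\tau_0\to\infty$ as $\delta\downarrow\delta_*$.

These functions are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$, so definable choice and the monotonicity theorem apply [23]. On some interval $(\delta_*,\delta_1)$, the function $\tau_0$ and a minimizer $\xi(\delta)$ are defined and $C^1$, and $\tau_0'\ne0$. Moreover $\tau_{\xi\xi}(\xi(\delta),\delta)$ vanishes either nowhere or identically on this interval.

Suppose it vanishes identically. Differentiation gives

$$-2\ell I\tau_\xi=f_0+\tau f_1,\qquad f_0=I_\xi-2I/\xi,\qquad f_1=2\ell'II_\xi,$$

where $f_0$ and $f_1$ are analytic near $\mathcal J\times\{\delta_*\}$. At the minimizer $f_0+\tau_0f_1=0$. This forces $I_\xi\ne0$, so $f_1\ne0$ and $\tau_0=-f_0/f_1$. Our supposition says that $D=f_0\partial_\xi f_1-f_1\partial_\xi f_0$ vanishes along the curve $\xi(\delta)$.

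If $D\not\equiv0$, this curve is given by a Puiseux series. Then $I$, $f_0$ and $f_1$ behave along it as powers of $\delta-\delta_*$, and so does $\tau_0=-f_0/f_1$. But by its definition $\tau_0$ is comparable to $\log(1/I)$, and hence to $|\log(\delta-\delta_*)|$. This is a contradiction.

If $D\equiv0$, then $f_0/f_1$ is independent of $\xi$. For fixed $\delta$ we get

$$I_\xi(1+2\tau_0\ell'I)=2I/\xi\qquad\text{on }\mathcal J.$$

The function $I$ has a zero on $\mathcal J$, since it is negative at the ends. Uniqueness for this differential equation and analyticity give $I\equiv0$, again a contradiction.

The minimum is therefore nondegenerate. Choose $\delta$ so that $\tau_0(\delta)$ is a large integer $n$. In the coordinates $(I,\tau)$, the map $F_\delta^{-n}$ subtracts $n$ from $\tau$, and the reflection changes the sign of $\tau$. Since $I_\xi\ne0$, the image of the stable arc is a graph over $I$, with a nondegenerate minimum of height $\tau_0(\delta)-n$. Its mirror image lies in $\mathcal W^u$. The two arcs have a quadratic tangency, and their separation has derivative $2\tau_0'\ne0$. ∎

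*Proof of the proposition.* A generic tangency persists under $C^3$-small changes of the family. By Lemmas 2 and 3, the true return maps, with the energy as parameter, have generic homoclinic tangencies of $\gamma_E$ at arbitrarily high energies. We apply two known results. Both concern only a neighborhood of the saddle and its homoclinic orbit.

The first is Duarte's theorem [24]. Arbitrarily near a generic tangency in a smooth family of area-preserving maps, there is an open parameter interval in which the saddle is homoclinically related to a horseshoe whose stable and unstable leaves have persistent generic tangencies. The invariant curves of the saddle accumulate on all these leaves. So the saddle itself has generic tangencies at a dense set of parameters in the interval; see also Ref. [25]. Let $\mathcal U$ be the union of such intervals, one for each of our tangencies. It is open and unbounded, and $\gamma_E$ has transverse homoclinic orbits throughout it.

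The second is the rescaling lemma [26]. Near a generic tangency, consider the return map that spends $k$ iterates near the saddle and a fixed number along the homoclinic excursion. On parameter intervals shrinking to the tangency, this map converges after rescaling, with its derivatives, to $(X,Y)\mapsto(Y,\,\lambda-X-Y^2)$ as $k\to\infty$. As $\lambda$ runs from $-1$ to $3$, the trace at one fixed point of the limit runs from $2$ to $-2$. For every large $k$ we can therefore choose an energy at which the corresponding periodic orbit is elliptic.

These orbits spend all but a bounded time in any given neighborhood of the saddle orbit. Their measures thus converge to $\nu_{\gamma_E}$, where $E$ is the energy of the tangency. The approximation property of the proposition consequently holds on a dense subset of $\mathcal U$. It is a closed condition on $E$, so it holds on all of $\mathcal U$. ∎

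The theorem has limits. Its energies are high and lie in narrow intervals near the stability boundaries of $\gamma_E$. We have not shown that they include the range $0.5\le E\le0.85$ studied in Ref. [4]. Nor does the proof decide whether the particular value $\mu=0.1$ is exceptional in part (b). For that value it gives only the proposition and part (c).

The convergence is slow, and necessarily so: an eigenstate must keep a weight at least of order $1/|\log\hbar|$ outside a small neighborhood of a hyperbolic orbit [27]. The scarred states found here owe their existence to minute stable islands inside the tangle. The argument therefore says nothing about uniformly hyperbolic systems, or about the typical scars seen at $\hbar=0.05$.

---

[1] S. W. McDonald and A. N. Kaufman, Phys. Rev. Lett. **42**, 1189 (1979).

[2] E. J. Heller, Phys. Rev. Lett. **53**, 1515 (1984).

[3] E. B. Bogomolny, Physica D **31**, 169 (1988).

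[4] D. Provost and M. Baranger, Phys. Rev. Lett. **71**, 662 (1993).

[5] S. Eswarathasan and S. Nonnenmacher, Ann. Inst. Fourier **67**, 2307 (2017), extending work of S. Brooks and of E. Vergini and D. Schneider.

[6] Y. Colin de Verdière and B. Parisse, Commun. Partial Differ. Equ. **19**, 1535 (1994).

[7] F. Faure, S. Nonnenmacher, and S. De Bièvre, Commun. Math. Phys. **239**, 449 (2003).

[8] A. Hassell, Ann. Math. **171**, 605 (2010).

[9] H. Li and X. Liu, arXiv:2606.02426; Z. Li and M. Zworski, arXiv:2609.36501.

[10] Y. Colin de Verdière, arXiv:0902.2095.

[11] S. Gomes and A. Hassell, J. Eur. Math. Soc. **24**, 1769 (2022).

[12] S. Nonnenmacher, arXiv:2606.12098.

[13] M. Baranger and K. T. R. Davies, Ann. Phys. (NY) **177**, 330 (1987).

[14] R. A. Pullen and A. R. Edmonds, J. Phys. A **14**, L477 (1981).

[15] J. V. Ralston, Commun. Math. Phys. **51**, 219 (1976); A. Voros, Ann. Inst. Henri Poincaré A **24**, 31 (1976).

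[16] V. Guillemin and T. Paul, arXiv:0901.2994, for the semiclassical normal form to all orders.

[17] M. Zworski, *Semiclassical Analysis* (AMS, Providence, 2012), Chap. 5.

[18] F. W. J. Olver, *Asymptotics and Special Functions* (Academic, New York, 1974), Chap. 6.

[19] R. Dujardin, arXiv:2306.08160.

[20] E. Fontich and C. Simó, Ergod. Th. Dynam. Sys. **10**, 295 and 319 (1990).

[21] S. Ushiki, C. R. Acad. Sci. Paris A **291**, 447 (1980).

[22] J. Moser, Commun. Pure Appl. Math. **9**, 673 (1956).

[23] L. van den Dries and C. Miller, Israel J. Math. **85**, 19 (1994); Duke Math. J. **84**, 497 (1996).

[24] P. Duarte, Ergod. Th. Dynam. Sys. **28**, 1781 (2008).

[25] A. Gorodetski, Commun. Math. Phys. **309**, 155 (2012); M. Garrido, P. Martín, and J. Paradela, arXiv:2411.02761.

[26] M. S. Gonchenko and S. V. Gonchenko, Regul. Chaotic Dyn. **14**, 116 (2009); A. Delshams, M. Gonchenko, and S. Gonchenko, arXiv:1407.5473.

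[27] N. Burq and M. Zworski, J. Am. Math. Soc. **17**, 443 (2004).
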